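\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\vphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\md}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\indi}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{mythm}{Theorem}[section]
\newtheorem{myprop}[mythm]{Proposition}
\newtheorem{mylem}[mythm]{Lemma}
\newtheorem{mycor}[mythm]{Corollary}
\newtheorem{myrmk}[mythm]{Remark}

\begin{document}

\title{Construction of Diffusions with Prescribed Walk Dimension Without Using Symmetry}
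\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
On every compact $\alpha$-regular annularly quasiconvex metric space, and for every $\gamma$ between $\alpha$ and the uniform walk dimension of the space, we construct a measure preserving diffusion with two-sided sub-Gaussian heat kernel estimates of exponent $\gamma$. No exponent above the uniform walk dimension occurs. In particular, the Sierpi\'nski carpet, with the Euclidean metric and the Hausdorff measure, carries a diffusion with two-sided \emph{Gaussian} estimates. The diffusions are non-symmetric and are driven by flows along loops of all scales.
\end{abstract}

\section{Introduction}

In $\R^n$ the number 2 has two meanings. It is the exponent in the space-time scaling of the Brownian motion, and it is the upper end of the range of indices of stable jump processes. The second meaning makes sense on general metric measure spaces. This paper is about the extent to which the first one does.

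Let $(M,d)$ be a compact metric space with more than one point, and let $\mu$ be an $\alpha$-regular measure on $M$, that is, $\mu(B(x,r))\asymp r^\alpha$ for $x\in M$ and $0<r\le\diam M$. For $\beta>0$, put
$$\Ee_\beta(u)=\int_M\int_M\frac{(u(x)-u(y))^2}{d(x,y)^{\alpha+\beta}}\mu(\md x)\mu(\md y),\qquad\Ff_\beta=\{u\in L^2(M;\mu):\Ee_\beta(u)<+\infty\}.$$
Following Grigor'yan and Yang \cite{GY18}, the \emph{walk dimension} $d_w$ of $M$ is the supremum of all $\beta$ for which $(\Ee_\beta,\Ff_\beta)$ is a regular Dirichlet form. They determined $d_w$ for the Sierpi\'nski gasket \cite{GY18} and the Sierpi\'nski carpet \cite{GY19} without reference to any diffusion.

For $\gamma>1$, by a \emph{$\gamma$-diffusion} we mean a conservative Feller process on $M$ with continuous paths which preserves $\mu$ and has a jointly continuous transition density satisfying
\begin{equation}\label{eqn_HK}
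p_t(x,y)\asymp\frac{C}{t^{\alpha/\gamma}}\exp\left(-c\left(\frac{d(x,y)^\gamma}{t}\right)^{\frac{1}{\gamma-1}}\right)\quad\text{for all }x,y\in M,\ t\in(0,1].
\end{equation}
As usual, the constants in the upper and lower bounds may differ. We do not require that $p_t(x,y)=p_t(y,x)$.

If a \emph{symmetric} $\gamma$-diffusion exists, then $\gamma=d_w$, see \cite{Pie00,Kum03,GHL03}. The converse problem, to construct a diffusion on a general space starting from $d_w$, is discussed in \cite{Gri22}. The classical constructions on fractals, such as \cite{BP88,BB92}, use self-similarity and many geometric symmetries. Cao and Qiu \cite{CQ21} found a carpet-like self-similar set which has no self-similar symmetric diffusion with sub-Gaussian estimates.

Our aim is to solve the existence problem in the range $\gamma>\alpha$ by allowing non-symmetric processes. The only geometric hypothesis is \emph{annular quasiconvexity} (cf. \cite{Kor07}), a quantitative way to say that $M$ is connected and has no local cut points.
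\begin{enumerate}
\item[(AQ)] There is $A\ge1$ such that for all $x,y,z\in M$, the points $y,z$ are joined by a curve of length at most $Ad(y,z)$ which avoids the open ball $B(x,A^{-1}\min\{d(x,y),d(x,z)\})$.
\end{enumerate}
Since $M$ need not be self-similar, we use a scale invariant version of $d_w$, based on the capacity condition from the theory of jump processes \cite{GHH18,Mur26}.
\begin{enumerate}
\item[$(\mathrm{C}_\beta)$] There is $C>0$ such that for all $x\in M$ and $0<r\le\diam M$, some $u\in C(M)$ satisfies $\indi_{B(x,r)}\le u\le\indi_{B(x,2r)}$ and $\Ee_\beta(u)\le Cr^{\alpha-\beta}$.
\end{enumerate}
The \emph{uniform walk dimension} $d_w^*$ is the supremum of all $\beta$ for which $(\mathrm{C}_\beta)$ holds. Lipschitz functions show that $d_w^*\ge2$. Our main result (Theorems \ref{thm_main} and \ref{thm_converse}) is the following.

\begin{quote}
\emph{Let $M$ satisfy} (AQ). \emph{Then $M$ carries a $\gamma$-diffusion for every $\gamma\in(\alpha,d_w^*)$, and for no $\gamma>d_w^*$.}
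\end{quote}

Thus \emph{every} such space of dimension $\alpha<2$ carries diffusions satisfying (\ref{eqn_HK}) for the given metric and the given measure. If $M$ is also quasi-self-similar, then $d_w^*=d_w$, so the walk dimension defined by jump processes is exactly the supremum of the walk dimensions of diffusions (Corollary \ref{cor_dw}). This applies to planar carpets with no symmetry at all. On the standard Sierpi\'nski carpet, where $\alpha\approx1.893$ and $d_w\approx2.097$, every $\gamma\in(\alpha,d_w]$ occurs. The choice $\gamma=2$ gives a diffusion with
$$p_t(x,y)\asymp\frac{C}{t^{\alpha/2}}\exp\left(-c\frac{|x-y|^2}{t}\right).$$
Hence the geometry of the carpet forces sub-Gaussian behavior only on reversible diffusions.

Non-reversible self-similar diffusions on the Sierpi\'nski gasket were constructed by Kumagai \cite{Kum95}, using its finite ramification. Drift perturbations of a given symmetric form are studied, for example, in \cite{Ito26}. Symmetric diffusions with other scaling exponents have been obtained by changing the measure or the metric \cite{Kig08,CQW25}. The idea of accelerating a diffusion by incompressible eddies of all sizes comes from turbulent transport in $\R^n$, see \cite{Owh04,AV23,ABK26}. Those papers rely on homogenization, which is not available on a general metric space. We know of no earlier construction of processes satisfying (\ref{eqn_HK}) for the given $d$ and $\mu$ from hypotheses like ours.

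Our method has three steps.

Firstly, at each scale $r$ of a lacunary sequence, we cover $M$ by a network of overlapping loops and send a flux of order $r^{\alpha-\gamma}$ around each loop. Since $\gamma>\alpha$, the coarser flows are weak at scale $r$. Since $\gamma<d_w^*$, the finer flows conduct little over the distance $r$, as we show by constructing test functions. So each scale is governed by its own loops.

Secondly, we choose the fluxes of nearby loops proportional to different powers of a large integer. Then fluxes of different loops can hardly cancel each other, and the flow has to mix, however the loops intersect. This gives an inequality that replaces the Poincar\'e inequality, with a constant that does not deteriorate from scale to scale.

Thirdly, we deduce that the approximating semigroups are uniformly analytic, estimate their heat kernels, and pass to the limit.

We do not treat spaces with local cut points, such as the gasket, nor the endpoint $\gamma=d_w^*$, nor the range $\gamma\le\alpha$. Remark \ref{rmk_sharp} shows that the lower end $\alpha$ cannot be replaced by $\alpha-\veps$ for any fixed $\veps>0$.

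The sections are arranged as follows. In section \ref{sec_loop}, we construct the loops. In section \ref{sec_rw}, we define the approximating random walks. In section \ref{sec_test}, we construct the test functions. In section \ref{sec_osc}, we prove the main inequality. In section \ref{sec_hk}, we estimate the heat kernels of the random walks. In section \ref{sec_diff}, we construct the diffusion. In section \ref{sec_conv}, we prove non-existence for $\gamma>d_w^*$ and identify $d_w$.

\section{Loops in $M$}\label{sec_loop}

In this section, we construct a network of overlapping bi-Lipschitz circles at every scale.

We assume (AQ) throughout. Taking $x=y$ in (AQ), we see that $d$ is bi-Lipschitz equivalent to the length metric. All our hypotheses and conclusions are bi-Lipschitz invariant; for $(\mathrm{C}_\beta)$, take maxima of cutoff functions of smaller balls. Hence we assume that $M$ is \emph{geodesic} and $\diam M=1$. Note that $\alpha\ge1$. We write $a\lesssim b$ if $a\le Cb$. In this section, constants depend only on $M$.

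From now on, a \emph{curve} is a 1-Lipschitz map $\sigma$ from a compact interval or a circle $\R/\ell\mathbb{Z}$ to $M$, and its \emph{length} $|\sigma|$ is the length of the parameter set. On a circle, $|s-t|$ denotes the circle distance. A \emph{loop of scale $r$} is a closed curve $\sigma$ with
$$c_0r\le|\sigma|<r/c_0,\qquad d(\sigma(s),\sigma(t))\ge c_0|s-t|\text{ for all }s,t,$$
where $c_0\in(0,1)$ is a small constant. A \emph{common arc} of two curves has the same parametrization in both, up to an isometry of the parameter.

\begin{myprop}\label{prop_net}
For every $r\in(0,1]$, there exist a finite set $V\subseteq M$ and a finite family $\Sigma$ of loops of scale $r$ with the following properties.
\begin{enumerate}[(a)]
\item $V$ is $r/2$-separated, the balls $B(x,2r)$, $x\in V$, cover $M$, and each $x\in V$ lies on a loop $\sigma_x\in\Sigma$.
\item For $K\ge1$, a ball of radius $Kr$ meets at most $C(K)$ loops of $\Sigma$. Any two of them are connected by a chain of at most $C(K)$ loops of $\Sigma$ in which consecutive loops have a common arc of length $\gtrsim r$.
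\end{enumerate}
\end{myprop}

The proof uses the following lemma.

\begin{mylem}\label{lem_loop}
Let $\tau:[-\rho,\rho]\to M$ be a curve with $d(\tau(s),\tau(t))\ge|s-t|/3$. Then there is a closed curve $\sigma$ with $|\sigma|\asymp\rho$ and $d(\sigma(s),\sigma(t))\gtrsim|s-t|$ which coincides with $\tau$ on $[-\frac{\rho}{6A},\frac{\rho}{6A}]$.
\end{mylem}

\begin{proof}
Call a pair $(\sigma,h)$ admissible if $\sigma:\R/\ell\mathbb{Z}\to M$ is a curve and there are $p,q\in[0,\rho]$ with $p+q\le\ell$ such that
$$\sigma=\tau\text{ on }[-p,q],\qquad d(\sigma(t),\tau(0))\ge h\text{ for }t\in[q,\ell-p].$$
Then $h\le\min\{p,q\}\le\rho$. By (AQ), there is an admissible pair with $p=q=\rho$, $h=\rho/(3A)$ and $\ell\le4A\rho$. With $\veps=1/(100A^2)$, this pair has $h-4\veps\ell\ge\rho/(6A)$. By the Arzel\`a--Ascoli theorem, some admissible pair maximizes $h-4\veps\ell$. For this pair, $h\ge\rho/(6A)$ and $2h\le\ell<h/(4\veps)$.

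Suppose that $\delta:=d(\sigma(s),\sigma(t))<\veps|s-t|$ for some $s,t$. Then $\delta<h/8$. By the assumption on $\tau$, one of the two parameters lies in $[q,\ell-p]$. So a geodesic from $\sigma(s)$ to $\sigma(t)$ stays at distance at least $h-\delta>0$ from $\tau(0)$. Replace by this geodesic the arc between $s$ and $t$ that does not contain $0$. The new curve is admissible with $h-\delta$, and $h-4\veps\ell$ increases by at least $4\veps(|s-t|-\delta)-\delta>0$. This contradicts maximality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_net}]
Let $Y$ be a maximal $r$-separated set. For $x\in Y$, take a geodesic segment $I_x$ of length $r/4$ starting at $x$. Let $V$ be the set of midpoints of these segments.

For distinct $x,y\in Y$ with $d(x,y)\le3r$, take a shortest geodesic from $I_x$ to $I_y$. Its length is in $[r/2,3r]$. Prolong it at its two ends by subsegments of $I_x$ and $I_y$ of length $r/8$, and call the result $\tau_{xy}$. If $z\in I_x$ and $z'$ on the connecting geodesic are at distances $a$ and $a'$ from the junction, then $\dist(z',I_x)=a'$, hence
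$$d(z,z')\ge\max\{a',a-a'\}\ge(a+a')/3.$$
The same holds at the other junction. The two prolongations are at distance at least $\frac23|\tau_{xy}|$ from each other. Therefore $d(\tau_{xy}(s),\tau_{xy}(t))\ge|s-t|/3$.

Let $\rho=r/100$. Remove a piece of length $\rho$ from both ends of each $I_x$ and each $\tau_{xy}$. Apply Lemma \ref{lem_loop} at points spaced $\rho/(6A)$ apart along the remaining arcs, and let $\Sigma$ consist of all resulting loops. They cover the remaining arcs, which gives (a). Consecutive loops along one arc have a common arc of length $\gtrsim r$. So do some loop of $I_x$ and some loop of $\tau_{xy}$, because the two remaining arcs share a segment of length at least $r/10$. Since $M$ is geodesic and doubling, (b) follows.
\end{proof}

\section{Random Walks on Nets}\label{sec_rw}

In this section, we superpose flows along the loops of all scales and obtain a sequence of non-reversible random walks.

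Fix $\gamma\in(\alpha,d_w^*)$ and put $\theta=\gamma-\alpha>0$. The construction has two large parameters, an integer $\Lambda$ and a number $L$, which will be fixed in this order in section \ref{sec_osc}. \emph{Until then, constants may depend on $M,\gamma,\Lambda$, but not on $L$ or on the indices of the scales.} For $k\ge1$, let
$$r_k=L^{-k},\qquad F_k=r_k^{-\theta}.$$
Let $V_k,\Sigma_k$ be given by Proposition \ref{prop_net} with $r=r_k$. Let $\Gamma_k$ be the union of the loops of $\Sigma_k$, and let $\pi_k:M\to V_k$ be a Borel nearest point map.

For $\sigma\in\Sigma_k$, let $B_\sigma=B(\sigma(0),r_k/c_0)$, and let $\Nn_\sigma$ be the set of loops of $\Sigma_k$ that meet $B_\sigma$. Color $\Sigma_k$ with the colors $1,2,\ldots$ so that the loops in each $\Nn_\sigma$ have different colors. By Proposition \ref{prop_net}(b), a number of colors depending only on $M$ suffices. Put $j_\sigma=\Lambda^i$ if $\sigma$ has color $i$.

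For $x,y\in V_k$ with $d(x,y)\le5r_k$, including $x=y$, fix a curve $[x,y]_k$ from $x$ to $y$ of length $\asymp r_k$ which consists of boundedly many arcs of loops of $\Sigma_k$. For instance, run once around $\sigma_x$ and then follow a chain from $\sigma_x$ to $\sigma_y$.

We define by induction a finite family $T_k$ of closed curves with positive weights, and a function $J_k\ge0$ on $V_k\times V_k$. Let $J_1=0$, and let $T_1$ consist of the loops $\sigma\in\Sigma_1$ with weights $j_\sigma F_1$. For $k\ge2$, cut each curve of $T_{k-1}$ into pieces of length between $r_k/2$ and $r_k$. Denote its successive cut points by $z_i$, and put $x_i=\pi_kz_i$. Let $J_k(x,y)$ be the total weight of all pieces with $(x_{i-1},x_i)=(x,y)$. Replacing each piece by $[x_{i-1},x_i]_k$, we get new closed curves, which keep their weights. Let $T_k$ consist of these curves and of the loops $\sigma\in\Sigma_k$ with weights $j_\sigma F_k$.

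For a bounded Borel function $w$ and a Lipschitz function $\vphi$ on $M$, write $\int_\sigma w\,\md\vphi=\int w(\sigma(t))(\vphi\circ\sigma)'(t)\md t$. The weighted sum of these integrals over $T_k$ is
\begin{equation}\label{eqn_T}
T_k(w,\vphi)=F_k\sum_{\sigma\in\Sigma_k}j_\sigma\int_\sigma w\,\md\vphi+\sum_{x,y\in V_k}J_k(x,y)\int_{[x,y]_k}w\,\md\vphi.
\end{equation}
Since the curves are closed, $\sum_yJ_k(x,y)=\sum_yJ_k(y,x)$. Hence neither sum in (\ref{eqn_T}) changes when a constant is added to $w$.

\begin{mylem}\label{lem_J}
If $L$ is large, then $J_k\lesssim F_{k-1}$ and $J_k\le F_k$ for all $k\ge2$.
\end{mylem}

\begin{proof}
Assume that $J_{k-1}\le F_{k-1}$. A loop spends time $\lesssim s$ in a ball of radius $s$. By (\ref{eqn_T}), the weighted time that $T_{k-1}$ spends in $B(y,3r_k)$ is therefore $\lesssim F_{k-1}r_k$. Each piece counted in $J_k(x,y)$ lies in this ball and has length at least $r_k/2$. Hence $J_k\le CF_{k-1}=CL^{-\theta}F_k\le F_k$.
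\end{proof}

Now fix $N\ge2$. For $x,y\in V_N$, let
$$q(x,y)=F_N\indi_{\{d(x,y)\le5r_N\}}+J_N(x,y),\qquad m(x)=\mu(\pi_N^{-1}(x))\asymp r_N^\alpha.$$
Let $\{X_t\}$ be the continuous time random walk on $V_N$ with generator
$$\Ll u(x)=\frac1{m(x)}\sum_{y\in V_N}q(x,y)(u(y)-u(x)).$$
We write $(\cdot,\cdot)$ and $\norm{\cdot}$ for the inner product and the norm of $L^2(V_N;m)$, and $\norm{\cdot}_2$ for unweighted $\ell^2$-norms. Since $\sum_yq(x,y)=\sum_yq(y,x)$, the measure $m$ is invariant, and
\begin{equation}\label{eqn_E}
\begin{aligned}
E(w,f)&:=-(\Ll w,f)=\sum_{x,y}q(x,y)w(y)(f(y)-f(x)),\\
D(u)&:=E(u,u)=\frac12\sum_{x,y}q(x,y)(u(x)-u(y))^2.
\end{aligned}
\end{equation}
The adjoint $\Ll^*$ arises from the same construction with all curves reversed. So everything proved below for $\Ll$ holds for $\Ll^*$ too.

\section{Test Functions}\label{sec_test}

In this section, we construct functions $f$ for which $E(w,f)$ is determined, up to a small error, by the flow $T_n$ at a single scale.

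First, we define averages along the loops. For $z\in M$, let $\nu_{N,z}$ be the unit mass at $\pi_Nz$. For $k<N$, define probability measures on $V_N$ by
$$\nu_\sigma=\frac1{|\sigma|}\int\nu_{k+1,\sigma(t)}\md t\quad(\sigma\in\Sigma_k),\qquad\nu_{k,z}=\nu_{\sigma_x}\quad(x=\pi_kz).$$
For $w:V_N\to\R$, put
$$w_k(z)=\int w\,\md\nu_{k,z},\qquad\Delta(\nu,\nu')=\iint|w(y)-w(y')|\nu(\md y)\nu'(\md y'),\qquad\omega_\sigma=\Delta(\nu_\sigma,\nu_\sigma).$$
Note that $\Delta$ satisfies the triangle inequality. If $\sigma,\sigma'\in\Sigma_k$ have a common arc of length $\gtrsim r_k$, then the average $\nu$ of $\nu_{k+1,z}$ over this arc satisfies $\nu\lesssim\nu_\sigma$ and $\nu\lesssim\nu_{\sigma'}$. Hence $\Delta(\nu_\sigma,\nu_{\sigma'})\lesssim\omega_\sigma+\omega_{\sigma'}$.

Fix $R\ge11$, depending only on $M$, such that all loops of $\Sigma_k$ and all curves $[x,y]_k$ have diameter less than $(R-2)r_k$, and such that for $\sigma\in\Sigma_k$, the ball $B(\pi_k\sigma(0),(R-1)r_k)$ contains $B_\sigma$ and all loops of $\Nn_\sigma$. For $y\in V_k$, let
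$$\Omega_k(y)=\sum_{\sigma\in\Sigma_k\text{ meeting }B(y,R'r_k)}\omega_\sigma\quad(k<N),\qquad\Omega_N(y)=\osc_{V_N\cap B(y,R'r_N)}w.$$
By Proposition \ref{prop_net}(b), we can fix $R'$, depending only on $M$, so large that
\begin{equation}\label{eqn_Delta}
\Delta(\nu,\nu')\lesssim\Omega_k(y)
\end{equation}
whenever each of $\nu,\nu'$ is either $\nu_{k,z}$ with $z\in B(y,Rr_k)$, or (for $k<N$) $\nu_\sigma$ with $\sigma\in\Sigma_k$ meeting $B(y,Rr_k)$. In particular, for such $z$ and $\sigma$,
\begin{equation}\label{eqn_avg}
|w_k(z)-w_k(y)|\lesssim\Omega_k(y),\qquad\frac1{r_k}\int|w_{k+1}(\sigma(t))-w_k(z)|\md t\lesssim\Omega_k(y).
\end{equation}
Finally, put $W_k=F_k^{1/2}\norm{\Omega_k}_2$. We write $\omega_\sigma(w)$, $W_k(w)$ to indicate the function.

\begin{myprop}\label{prop_test}
There exist $b\in(\theta,1)$ and $C_1>0$, independent of $L$, with the following property. For $n<N$ and $x\in V_n$, there are functions $A_k:V_k\to[0,+\infty)$, $n<k\le N$, supported in $B(x,(R+8)r_n)$, such that:
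\begin{enumerate}[(a)]
\item $\norm{A_k}_2^2\lesssim(C_1L^{-b})^{k-n}$.
\item $A_{n+1}(y)\ge1/L$ if $y\in B(x,Rr_n)$ and $\dist(y,\Gamma_n)\le2r_{n+1}$.
\item Let $\vphi$ be an $r_n^{-1}$-Lipschitz function vanishing outside $B(x,Rr_n)$. Then there is $f:V_N\to\R$ such that each $f(y)$ is a convex combination of values of $\vphi$ in $B(y,2r_n)$, and for all $w:V_N\to\R$,
$$|E(w,f)-T_n(w_{n+1},\vphi)|\lesssim\Rr_x(w):=\sum_{k=n+1}^NF_k\sum_{y\in V_k}\Omega_k(y)A_k(y).$$
\end{enumerate}
\end{myprop}

It is important that $A_k$ does not depend on $\vphi$. By (a), the Cauchy--Schwarz inequality and the bounded overlap of the supports,
\begin{equation}\label{eqn_R}
\Bigl(\sum_{x\in V_n}\Rr_x(w)^2\Bigr)^{1/2}\lesssim F_n^{1/2}\sum_{k=n+1}^N\kappa^{k-n}W_k(w),\qquad\kappa=(C_1L^{\theta-b})^{1/2}.
\end{equation}

We prepare the proof with two lemmas. For a Lipschitz function $\vphi$ and $y\in V_k$, let
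$$a_k(\vphi)(y)=r_k\Lip(\vphi|_{B(y,4r_k)}).$$

\begin{mylem}\label{lem_cut}
There is $b\in(\theta,1)$ such that for all $k$, $z\in M$ and $r\in[r_k/20,1/2]$, some Lipschitz function $\psi$ satisfies $\indi_{B(z,r)}\le\psi\le\indi_{B(z,3r)}$ and $\norm{a_k(\psi)}_2^2\lesssim(r_k/r)^b$.
\end{mylem}

\begin{proof}
If $r\le100r_k$, any $r^{-1}$-Lipschitz cutoff function will do. Let $r>100r_k$. Take $\beta>\gamma$ such that $(\mathrm{C}_\beta)$ holds, and let $u$ be the corresponding function for $B(z,6r/5)$. Let $\{\chi_y\}_{y\in V_k}$ be a partition of unity with $\chi_y$ supported in $B(y,3r_k)$ and $\Lip\chi_y\lesssim1/r_k$. Put $\psi=\sum_y\bar u_y\chi_y$, where $\bar u_y$ is the mean of $u$ over $B(y,r_k)$. Then $\indi_{B(z,r)}\le\psi\le\indi_{B(z,3r)}$ and
$$a_k(\psi)(y)^2\lesssim r_k^{-2\alpha}\iint_{B(y,8r_k)^2}(u(z')-u(z''))^2\mu(\md z')\mu(\md z'').$$
Summing over $y$, we get $\norm{a_k(\psi)}_2^2\lesssim r_k^{\beta-\alpha}\Ee_\beta(u)\lesssim(r_k/r)^{\beta-\alpha}$.

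For $r=1/10$, the function $\psi$ drops from 1 to 0 along a geodesic, so $1\lesssim r_k^{-1}\norm{a_k(\psi)}_2^2$ by the Cauchy--Schwarz inequality. Letting $k\to+\infty$ gives $\beta-\alpha\le1$. Hence we may take any $b\in(\theta,\beta-\alpha)$.
\end{proof}

The next lemma is a Whitney type extension from $\Gamma_k$. It nearly preserves a function on the loops and makes its energy at the next scale small.

\begin{mylem}\label{lem_Q}
For every $k$, there are a map $Q_k$ on Lipschitz functions and a function $\rho_k:V_{k+1}\to[0,+\infty)$ with $\sum_{y:\pi_ky=x}\rho_k(y)^2\le C_1L^{-b}$ for all $x\in V_k$, such that for all $\vphi$, $z\in M$ and $y\in V_{k+1}$:
\begin{enumerate}[(a)]
\item $Q_k\vphi(z)$ is a convex combination of values of $\vphi$ in $B(z,r_k)$.
\item $a_{k+1}(Q_k\vphi)(y)\le\rho_k(y)\,a_k(\vphi)(\pi_ky)$.
\item If $\dist(y,\Gamma_k)\le2r_{k+1}$, then $\rho_k(y)\ge1/L$ and $|Q_k\vphi(y)-\vphi(y)|\lesssim a_k(\vphi)(\pi_ky)/L$.
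\end{enumerate}
\end{mylem}

\begin{proof}
Let $h(z)=\frac1{20}\min\{r_k,\max\{r_{k+1},\dist(z,\Gamma_k)\}\}$. Choose finitely many points $v$ such that the balls $B(v,h(v))$ cover $M$ and the balls $B(v,h(v)/5)$ are disjoint. Let $\psi_v$ be given by Lemma \ref{lem_cut} for the ball $B(v,h(v))$ and the index $k+1$. Put
$$Q_k\vphi=\frac{\sum_v\vphi(v)\psi_v}{\sum_v\psi_v}.$$
Then (a) holds. Let $Z_y$ be the set of $v$ such that $B(v,3h(v))$ meets $B(y,4r_{k+1})$. Since $h$ is $\frac1{20}$-Lipschitz and $h\ge r_{k+1}/20$, all $v\in Z_y$ satisfy $h(v)\asymp h(y)$ and $d(v,y)\lesssim h(y)$. Hence $\#Z_y\lesssim1$. Also $Z_y\subseteq B(\pi_ky,4r_k)$, so
$$|\vphi(v)-\vphi(y)|\lesssim\frac{h(y)}{r_k}a_k(\vphi)(\pi_ky)\quad\text{for }v\in Z_y.$$
Since $\sum_v\psi_v\ge1$, we obtain (b) and (c) with
$$\rho_k(y)=C\sum_{v\in Z_y}\frac{h(v)}{r_k}a_{k+1}(\psi_v)(y)+\frac1L\indi_{\{\dist(y,\Gamma_k)\le2r_{k+1}\}}.$$

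The set $\Gamma_k\cap B(x,5r_k)$ is covered by boundedly many curves of length $\lesssim r_k$. Hence $B(x,4r_k)$ contains $\lesssim2^i$ points $v$ with $h(v)\asymp2^{-i}r_k$, and $\lesssim L$ points $y\in V_{k+1}$ with $\dist(y,\Gamma_k)\le2r_{k+1}$. By Lemma \ref{lem_cut} and $b<1$,
$$\sum_{y:\pi_ky=x}\rho_k(y)^2\lesssim\sum_{i=0}^\infty2^i\,2^{-2i}\Bigl(\frac{2^i}{L}\Bigr)^b+\frac1L\lesssim L^{-b}.$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_test}]
Let $A_n$ be the indicator function of $V_n\cap B(x,(R+4)r_n)$, and let $A_{k+1}(y)=\rho_k(y)A_k(\pi_ky)$. The claim on the supports, (a) and (b) follow from Lemma \ref{lem_Q}. Put $\vphi_n=\vphi$, $\vphi_{k+1}=Q_k\vphi_k$ and $f=\vphi_N|_{V_N}$. Then $a_k(\vphi_k)\le A_k$, and $f(y)$ is a convex combination as required. For $n<k\le N$, let
$$S_k=\sum_{y',y\in V_k}J_k(y',y)w_k(y)(\vphi_k(y)-\vphi_k(y')),\qquad e_k=F_k\sum_{y\in V_k}\Omega_k(y)A_k(y).$$
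It suffices to prove the following three estimates and to add them up:
$$|T_{k-1}(w_k,\vphi_{k-1})-S_k|\lesssim e_k,\qquad|T_k(w_{k+1},\vphi_k)-S_k|\lesssim e_k\ \ (k<N),\qquad|E(w,f)-S_N|\lesssim e_N.$$

For the first estimate, consider a curve of $T_{k-1}$ with cut points $z_i$ and $x_i=\pi_kz_i$. It lies in $\Gamma_{k-1}$, so $A_{k-1}(\pi_{k-1}x_i)/L\le A_k(x_i)$ by Lemma \ref{lem_Q}(c). By (\ref{eqn_avg}), the integral of $w_k\,\md\vphi_{k-1}$ over the piece from $z_{i-1}$ to $z_i$ equals
$$w_k(x_i)(\vphi_{k-1}(z_i)-\vphi_{k-1}(z_{i-1}))+O(\Omega_k(x_i)A_k(x_i)).$$
The numbers $\delta_i=\vphi_{k-1}(z_i)-\vphi_k(x_i)$ satisfy $|\delta_i|\lesssim A_k(x_i)$, again by Lemma \ref{lem_Q}(c). Summation by parts along the closed curve gives
$$\Bigl|\sum_iw_k(x_i)(\delta_i-\delta_{i-1})\Bigr|=\Bigl|\sum_i(w_k(x_{i+1})-w_k(x_i))\delta_i\Bigr|\lesssim\sum_i\Omega_k(x_i)A_k(x_i).$$
By Lemma \ref{lem_J}, the total weight of the pieces with $x_i=y$ is $\lesssim F_k$. The first estimate follows.

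For the second estimate, let $\tau$ be one of the curves in (\ref{eqn_T}), running from $z'$ to $z$, where $z'=z$ for a loop. On the part of $\tau$ in $\pi_k^{-1}(y)$ we have $|(\vphi_k\circ\tau)'|\le A_k(y)/r_k$. By (\ref{eqn_avg}),
$$\Bigl|\int_\tau w_{k+1}\md\vphi_k-w_k(z)(\vphi_k(z)-\vphi_k(z'))\Bigr|\lesssim\sum_{y\in\pi_k(\tau)}\Omega_k(y)A_k(y).$$
The weights in (\ref{eqn_T}) are $\lesssim F_k$, and each $y$ occurs for boundedly many $\tau$. This proves the second estimate.

Finally, by (\ref{eqn_E}),
$$E(w,f)-S_N=\frac{F_N}2\sum_{d(y,y')\le5r_N}(w(y)-w(y'))(f(y)-f(y')).$$
Here $|f(y)-f(y')|\lesssim A_N(y)+A_N(y')$, as is seen by passing through a midpoint of $y$ and $y'$. This gives the third estimate.
\end{proof}

\section{Oscillation Estimate}\label{sec_osc}

In this section, we fix $\Lambda$ and $L$ and prove the inequality that replaces the Poincar\'e inequality.

\begin{mythm}\label{thm_osc}
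One can choose $\Lambda$ and $L$ such that for all $N\ge2$, $1\le n\le N$ and $u:V_N\to\R$,
$$W_n(u)\lesssim D(u)^{1/2}+r_n^{\gamma/2}\norm{\Ll u}.$$
\end{mythm}

The reason for our choice of $j_\sigma$ is the next lemma. It says that the restriction of the flow to a set can be nearly divergence free only if the set does not split the loops. For a Borel function $\chi:M\to\{0,1\}$ and a loop $\sigma$, let
$$\tilde\omega_\sigma(\chi)=\frac1{|\sigma|^2}\iint|\chi(\sigma(s))-\chi(\sigma(t))|\md s\,\md t.$$
For $\sigma\in\Sigma_n$, let $\Phi_\sigma$ be the set of $r_n^{-1}$-Lipschitz functions that vanish outside $B_\sigma$.

\begin{mylem}\label{lem_slice}
There is $C_0$, depending only on $M$ and not on $\Lambda$, such that for all $\sigma\in\Sigma_n$ and all $\chi$,
$$\tilde\omega_\sigma(\chi)\le C_0\sup_{\vphi\in\Phi_\sigma}\sum_{\tau\in\Nn_\sigma}j_\tau\int_\tau\chi\,\md\vphi+\frac{C_0}\Lambda\sum_{\tau\in\Nn_\sigma}\tilde\omega_\tau(\chi).$$
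\end{mylem}

\begin{proof}
Fix a parameter value $a$ of $\sigma$, and put
$$\psi(z)=\frac1{r_n}\max_t\bigl(c_0|t-a|-d(z,\sigma(t))\bigr)_+.$$
Then $\psi\in\Phi_\sigma$ and $\psi(\sigma(t))=c_0|t-a|/r_n$. For $\tau\in\Nn_\sigma$, consider the signed number of crossings
$$n_\tau(s)=\sum_{t:\psi(\tau(t))=s}\chi(\tau(t))\,\mathrm{sign}\,(\psi\circ\tau)'(t).$$
By the area formula \cite[3.2.5]{Fed69}, this is a finite sum for a.e. $s$, and for all Lipschitz $g$,
$$\int_\tau\chi\,\md(g\circ\psi)=\int g'(s)n_\tau(s)\md s.$$
Take $g(0)=0$ and $g'=\mathrm{sign}\sum_\tau j_\tau n_\tau$. Then $g\circ\psi\in\Phi_\sigma$, so $\int|\sum_\tau j_\tau n_\tau|\md s$ is at most the supremum in the statement.

Since $\tau$ is closed, replacing $\chi$ by $1-\chi$ only changes the sign of $n_\tau$ a.e. Hence
$$\int|n_\tau(s)|\md s\le\frac1{r_n}\min\bigl\{|\{\chi\circ\tau=1\}|,|\{\chi\circ\tau=0\}|\bigr\}\lesssim\tilde\omega_\tau(\chi).$$

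The $n_\tau(s)$ are integers, and the $j_\tau$ are different powers of $\Lambda$. If $\sum_\tau j_\tau n_\tau(s)=0$ and not all $n_\tau(s)$ vanish, then the non-zero $n_\tau(s)$ of the lowest color is divisible by $\Lambda$. Therefore
$$\indi_{\{n_\sigma(s)\ne0\}}\le\Bigl|\sum_\tau j_\tau n_\tau(s)\Bigr|+\frac1\Lambda\sum_\tau|n_\tau(s)|.$$
For $0<t<|\sigma|/2$, we have $n_\sigma(c_0t/r_n)=\chi(\sigma(a+t))-\chi(\sigma(a-t))$. Integrate the last inequality in $s$ and average over $a$. The left hand side becomes $\frac{c_0|\sigma|}{2r_n}\tilde\omega_\sigma(\chi)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_osc}]
Since $q\ge F_N$ on pairs at distance at most $5r_N$, we have $W_N(u)\lesssim D(u)^{1/2}$. Let $n<N$, $\sigma\in\Sigma_n$, $x=\pi_n\sigma(0)$ and $U_x=V_N\cap B(x,(R+2)r_n)$.

First, let $w:V_N\to[0,1]$ and $\chi=\indi_{\{w_{n+1}>1/2\}}$. Let $z\in M$ and $\nu=\nu_{n+1,z}$. Using $w(y)(1-w(y'))\le w(y)(1-w(y))+|w(y)-w(y')|$, we get
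$$\int|w-\chi(z)|\md\nu\le2w_{n+1}(z)(1-w_{n+1}(z))\le2\int w(1-w)\md\nu+2\Delta(\nu,\nu).$$
Let $\veps_\tau$ be the average of the left hand side over $z=\tau(t)$, for $\tau\in\Nn_\sigma$. The proportion of $t$ with $\pi_{n+1}\tau(t)=y$ is $\lesssim1/L$. By (\ref{eqn_Delta}) and Proposition \ref{prop_test}(b),
$$\veps_\tau\lesssim\int w(1-w)\md\nu_\tau+F_n^{-1}\Rr_x(w).$$
Moreover, $|\omega_\tau(w)-\tilde\omega_\tau(\chi)|\le2\veps_\tau$, and $|\int_\tau(w_{n+1}-\chi)\md\vphi|\lesssim\veps_\tau$ for $\vphi\in\Phi_\sigma$.

Let $\vphi\in\Phi_\sigma$. The function $f$ of Proposition \ref{prop_test}(c) is bounded by a constant and vanishes outside $U_x$. Hence
$$|T_n(w_{n+1},\vphi)|\lesssim\sum_{y\in U_x}|\Ll w(y)|m(y)+\Rr_x(w).$$
In the second sum of (\ref{eqn_T}), subtract the constant $w_n(x)$ from $w_{n+1}$. By Lemma \ref{lem_J} and (\ref{eqn_avg}), this sum is $O(L^{-\theta}F_n\Omega_n(x))$. Now Lemma \ref{lem_slice} gives
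\begin{equation}\label{eqn_local}
\begin{aligned}
\omega_\sigma(w)-\frac{C_0}\Lambda\sum_{\tau\in\Nn_\sigma}\omega_\tau(w)\lesssim{}&L^{-\theta}\Omega_n(x)+\frac{\Rr_x(w)}{F_n}\\
&+\frac1{F_n}\sum_{y\in U_x}|\Ll w(y)|m(y)+\sum_{\tau\in\Nn_\sigma}\int w(1-w)\md\nu_\tau.
\end{aligned}
\end{equation}

Next, let $u$ be arbitrary. Fix a smooth non-decreasing function $G$ with $G=0$ on $(-\infty,0]$ and $G=1$ on $[1,+\infty)$. For $\delta>0$ and $t\in\R$, let $G_t(s)=G((s-t)/\delta)$. We apply (\ref{eqn_local}) to $w=G_t(u)$ and integrate over $t\in\R$. We have
$$\int|G_t(s)-G_t(s')|\md t=|s-s'|,\qquad\int G_t(s)(1-G_t(s))\md t\le\delta.$$
So $\omega_\tau$, $\Omega_k$ and $\Rr_x$ integrate to the same quantities for $u$. Since $\int G_t'(s)\md t=1$ and $\int|G_t''(s)|\md t\lesssim1/\delta$, Taylor's formula yields
$$\int|\Ll(G_t(u))(y)|m(y)\md t\le|\Ll u(y)|m(y)+\frac C\delta\sum_{y'}q(y,y')(u(y')-u(y))^2.$$
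Let $D_x=\sum_{y\in U_x}\sum_{y'}q(y,y')(u(y')-u(y))^2$. The terms involving $\delta$ add up to $O(\delta+D_x/(\delta F_n))$. Optimizing in $\delta$, we obtain, with all quantities now taken for $u$,
$$\omega_\sigma-\frac{C_0}\Lambda\sum_{\tau\in\Nn_\sigma}\omega_\tau\lesssim L^{-\theta}\Omega_n(x)+\frac{\Rr_x(u)}{F_n}+\frac{r_n^{\alpha/2}}{F_n}\norm{\indi_{U_x}\Ll u}+\Bigl(\frac{D_x}{F_n}\Bigr)^{1/2}.$$

Finally, take $\ell^2$-norms over $\sigma\in\Sigma_n$. The numbers $\#\Nn_\sigma$ and $\#\{\sigma:\tau\in\Nn_\sigma\}$ are bounded by a constant $C_2$ depending only on $M$. Fix $\Lambda\ge4C_0C_2$. Then the sum on the left hand side can be absorbed. Since $\norm{\Omega_n}_2^2\lesssim\sum_\sigma\omega_\sigma^2$, so can the term $L^{-\theta}\Omega_n(x)$, if $L$ is large. Multiplying by $F_n^{1/2}$ and using (\ref{eqn_R}), we arrive at
$$W_n\le C_3\bigl(D(u)^{1/2}+r_n^{\gamma/2}\norm{\Ll u}\bigr)+C_3\sum_{k=n+1}^N\kappa^{k-n}W_k$$
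for all $n\le N$, where $C_3$ does not depend on $L$. Since $b>\theta$, we can fix $L$ so large that $C_3\sum_{i\ge1}\kappa^i\le1/2$. Downward induction on $n$ gives $W_n\le2C_3(D(u)^{1/2}+r_n^{\gamma/2}\norm{\Ll u})$.
\end{proof}

\section{Heat Kernels of the Random Walks}\label{sec_hk}

In this section, we estimate the density $p^N_t(x,y)$ of $P_t=e^{t\Ll}$ with respect to $m$. From now on, constants may depend on $L$, but never on $N$. Balls in this section are intersected with $V_N$.

\begin{mythm}\label{thm_hk}
For $0<t\le t'\le1$ and $x,x',y,y'\in V_N$, we have $p^N_t(x,y)\lesssim t^{-\alpha/\gamma}$ and
\begin{equation}\label{eqn_reg}
|p^N_t(x,y)-p^N_{t'}(x',y')|\lesssim t^{-\alpha/\gamma}\left(\frac{t'-t}t+\Bigl(\frac{d(x,x')+d(y,y')}{t^{1/\gamma}}\Bigr)^{\theta/2}\right).
\end{equation}
Moreover, for all $t,\rho\in(0,1]$, the walk and its adjoint satisfy
\begin{equation}\label{eqn_tail}
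\limsup_{N\to+\infty}\max_{x\in V_N}\PP_x[d(X_t,x)\ge\rho]\le C\exp\bigl(-c(\rho^\gamma/t)^{\frac1{\gamma-1}}\bigr).
\end{equation}
\end{mythm}

The proof requires four lemmas. Put
$$O_n(u)^2=\sum_{x\in V_n}\Bigl(\osc_{B(x,10r_n)}u\Bigr)^2,\qquad H_n(u)=F_nO_n(u)^2,\qquad H_n^*(u)=\max_{n\le k\le N}H_k(u).$$

\begin{mylem}\label{lem_H}
For every $\eta>0$, there is $C_\eta$ such that for all $n\le N$ and all $u$,
$$H_n^*(u)\le C_\eta D(u)+\eta r_n^\gamma\norm{\Ll u}^2.$$
\end{mylem}

\begin{proof}
Let $x\in V_n$ and $z\in B(x,10r_n)$. Then $u(z)=u_N(z)$ and $|u_n(z)-u_n(x)|\lesssim\Omega_n(x)$. For $n\le k<N$, the number $u_k(z)$ is an average of values of $u_{k+1}$ at distance $\lesssim r_k$ from $z$. Applying (\ref{eqn_avg}) along geodesics, we get
$$|u_{k+1}(z)-u_k(z)|\lesssim\max\{\Omega_{k+1}(y):y\in V_{k+1},\ d(x,y)\le Cr_n\}.$$
Hence $O_n\lesssim\sum_{k\ge n}\norm{\Omega_k}_2=\sum_{k\ge n}F_k^{-1/2}W_k$. Since $\theta>0$, Theorem \ref{thm_osc} gives
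$$H_n\lesssim D(u)+r_n^\gamma\norm{\Ll u}^2.$$

For $k\ge n$, two points of $B(x,10r_n)$ are connected by a chain of $\lesssim r_n/r_k$ distinct overlapping balls $B(y,10r_k)$, $y\in V_k$, along a geodesic. By the Cauchy--Schwarz inequality, $O_n^2\lesssim(r_n/r_k)O_k^2$. So for $n+i\le N$,
$$H_n\lesssim L^{(1-\theta)i}H_{n+i}\lesssim L^{(1-\theta)i}D(u)+L^{-(\gamma+\theta-1)i}r_n^\gamma\norm{\Ll u}^2.$$
For $n+i>N$, we have $H_n\lesssim L^iH_N\lesssim L^iD(u)$. Since $\gamma+\theta>1$, a large $i$ gives the required bound for $H_n$, and hence for $H_n^*$.
\end{proof}

\begin{mylem}\label{lem_f}
For $n<N$, there are functions $f_x$ on $V_N$, $x\in V_n$, with $\indi_{B(x,3r_n)}\le f_x\le\indi_{B(x,8r_n)}$ and
$$\sum_{x\in V_n}E(u,f_x)^2\lesssim F_nH_n^*(u)\quad\text{for all }u.$$
\end{mylem}

\begin{proof}
Apply Proposition \ref{prop_test}(c) to $\vphi=\min\{1,(6-d(x,\cdot)/r_n)_+\}$. Subtracting $u_n(x)$ from $u_{n+1}$ and using (\ref{eqn_avg}), we get $|T_n(u_{n+1},\vphi)|\lesssim F_n\Omega_n(x)$. By (\ref{eqn_R}), $\sum_xE(u,f_x)^2\lesssim F_n\max_{k\ge n}W_k^2$. For $\sigma\in\Sigma_k$, the measure $\nu_\sigma$ is supported within distance $\lesssim r_k$ of $\sigma$. Hence $W_k^2\lesssim H_k$.
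\end{proof}

\begin{mylem}\label{lem_analytic}
$\norm{\Ll P_t}\lesssim1/t$ for all $t\in(0,1]$.
\end{mylem}

\begin{proof}
It suffices to show that $\norm{(\zeta-\Ll)^{-1}}\lesssim1/|\zeta|$ on the line $\mathrm{Re}\,\zeta=1$. Indeed, the Neumann series then extends this bound to a sector, and the Cauchy integral for $P_t$ gives the claim, with a constant depending only on that in the resolvent bound (see \cite[Chapter 2, Theorem 5.2]{Paz83}).

Let $u$ be complex valued and $g=(\zeta-\Ll)u$. We extend $D$ and $H_k$ by adding their values on the real and imaginary parts. Then
$$D(u)\le\mathrm{Re}(g,u)\le\norm g\norm u,\qquad\norm{\Ll u}\le\norm g+|\zeta|\norm u.$$
The case $|\zeta|\ge2\norm{\Ll}$ is trivial. Since $\norm{\Ll}\lesssim r_N^{-\gamma}$, in the other case there is $n<N$ with $r_n^{-\gamma}\asymp|\zeta|$. From $\zeta(u,f_x)=(g,f_x)-E(u,f_x)$ and $(1,f_x)\asymp r_n^\alpha$, we get
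$$|\zeta|\max_{B(x,2r_n)}|u|\lesssim r_n^{-\alpha/2}\norm{\indi_{B(x,8r_n)}g}+r_n^{-\alpha}|E(u,f_x)|+|\zeta|\osc_{B(x,10r_n)}u.$$
Square this, multiply by $r_n^\alpha$ and sum over $x\in V_n$. By Lemmas \ref{lem_f} and \ref{lem_H}, for $\eta\in(0,1)$,
$$|\zeta|^2\norm u^2\lesssim\norm g^2+|\zeta|H_n^*(u)\lesssim\norm g^2+C_\eta|\zeta|\norm g\norm u+\eta|\zeta|^2\norm u^2.$$
For small $\eta$, this gives $|\zeta|\norm u\lesssim\norm g$.
\end{proof}

\begin{mylem}\label{lem_smooth}
For $t\in(0,1]$, we have $\norm{P_tg}_\infty\lesssim t^{-\alpha/(2\gamma)}\norm g$ and $H_1^*(P_tg)\lesssim\norm g^2/t$.
\end{mylem}

\begin{proof}
Let $u=P_tg$ and $\norm g=1$. By Lemma \ref{lem_analytic}, $\norm{\Ll u}\lesssim1/t$ and $D(u)\lesssim1/t$. By Lemma \ref{lem_H}, $H_k(u)\lesssim1/t$ whenever $r_k^\gamma\le t$. Let $n$ be the least such $k\le N$, or $n=N$ if there is none. Then $r_n^\gamma\gtrsim t$, and
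$$\sum_{x\in V_n}\max_{B(x,2r_n)}u^2\lesssim t^{-\alpha/\gamma}.$$
Indeed, the sum is $\lesssim r_N^{-\alpha}$ if $n=N$, and it is $\lesssim r_n^{-\alpha}+O_n(u)^2\lesssim r_n^{-\alpha}+r_n^\theta/t$ if $n<N$. This proves the first claim. If $r_k^\gamma>t$, then $k\le n$, and $O_k(u)^2$ is bounded by a multiple of the same sum. Hence $H_k(u)\lesssim r_k^{-\theta}t^{-\alpha/\gamma}\le1/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_hk}]
For $x\ne x'$, use Lemma \ref{lem_smooth} with $r_k\asymp d(x,x')$ to get
$$|P_tg(x)-P_tg(x')|\lesssim d(x,x')^{\theta/2}t^{-1/2}\norm g.$$
The same lemma for the adjoint gives $\norm{p^N_t(\cdot,y)}\lesssim t^{-\alpha/(2\gamma)}$. Since $p^N_t(\cdot,y)=P_{t/2}\,p^N_{t/2}(\cdot,y)$, we obtain the bound on $p^N_t$ and the H\"older estimate in $x$. The estimate in $y$ follows by passing to the adjoint. Since $\partial_tP_t=P_{t/3}(\Ll P_{t/3})P_{t/3}$, we have $|\partial_tp^N_t|\lesssim t^{-1-\alpha/\gamma}$. This proves (\ref{eqn_reg}).

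Let $f=f_x$ be as in Lemma \ref{lem_f}. By Lemma \ref{lem_smooth},
$$|(P_tg-g,f)|\le\int_0^t|E(P_sg,f)|\md s\lesssim(tF_n)^{1/2}\norm g,$$
that is, $\norm{P_t^*f-f}\lesssim(tF_n)^{1/2}$. Applying $P_t^*$ gives $\norm{P_{2t}^*f-P_t^*f}_\infty\lesssim(t/r_n^\gamma)^{\theta/(2\gamma)}$. Summing over the times $t/2,t/4,\ldots$, we get
$$\norm{P_t^*f-f}_\infty\lesssim(t/r_n^\gamma)^{\theta/(2\gamma)}.$$
For $y\in V_N$ and $x=\pi_ny$, we have $f(y)=1$ and $f=0$ outside $B(y,10r_n)$. The roles of $\Ll$ and $\Ll^*$ can be exchanged. Hence there is $\delta\in(0,1)$ such that both walks satisfy
$$\PP_y[d(X_t,y)\ge r]\le1/4\quad\text{for all }y\in V_N,\ r\in[10r_{N-1},1],\ t\le\delta r^\gamma.$$

We conclude by the usual iteration, cf. \cite{Bar98}. Let $S$ be the first time at which $d(X_t,X_0)\ge2r$. By the strong Markov property, $\PP_y[S\le\delta r^\gamma]\le1/2$. So $\EE_y\exp(-S/(\delta r^\gamma))\le(1+e^{-1})/2=:e^{-c_1}$. The jumps have size at most $5r_N\le r$. To reach the distance $\rho$, the walk therefore needs at least $\lfloor\rho/(3r)\rfloor$ successive displacements of this kind. Hence
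$$\PP_y[d(X_t,y)\ge\rho]\le\exp\Bigl(\frac t{\delta r^\gamma}-c_1\Bigl\lfloor\frac\rho{3r}\Bigr\rfloor\Bigr).$$
Take $r=K(t/\rho)^{1/(\gamma-1)}$ with a large constant $K$. If $r\le\rho$, this choice is allowed for large $N$ and gives (\ref{eqn_tail}). If $r>\rho$, then (\ref{eqn_tail}) is trivial for large $C$.
\end{proof}

\section{Diffusion on $M$}\label{sec_diff}

In this section, we let $N\to+\infty$ and prove the two-sided estimate for the limit.

\begin{mythm}\label{thm_main}
Let $(M,d,\mu)$ be a compact $\alpha$-regular space satisfying \emph{(AQ)}. Then $M$ carries a $\gamma$-diffusion for every $\gamma\in(\alpha,d_w^*)$.
\end{mythm}

\begin{proof}
The kernels $p^N_t(\pi_Nx,\pi_Ny)$ on $M$ have $\mu$-integral 1 in each variable and satisfy the Chapman--Kolmogorov equation. By Theorem \ref{thm_hk} and the Arzel\`a--Ascoli argument, a subsequence converges locally uniformly on $(0,1]\times M\times M$. By the Chapman--Kolmogorov equation, it converges for all $t>0$. The limit $p_t(x,y)$ is continuous, has the same two properties, and satisfies (\ref{eqn_reg}). Moreover, for all $t,\rho>0$,
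\begin{equation}\label{eqn_lim}
p_t\lesssim\max\{1,t^{-\alpha/\gamma}\},\qquad\int_{M\setminus B(x,\rho)}(p_t(x,y)+p_t(y,x))\mu(\md y)\le Ce^{-c(\rho^\gamma/t)^{1/(\gamma-1)}}.
\end{equation}
The second bound is trivial if $t>1$ or $\rho>1$. Hence $p_t$ defines a conservative Feller semigroup preserving $\mu$. The right hand side of the second bound is $o(t)$ as $t\to0$, so the associated process has continuous paths.

First, we prove the upper bound in (\ref{eqn_HK}). In the integral
$$p_t(x,y)=\int_Mp_{t/2}(x,z)p_{t/2}(z,y)\mu(\md z),$$
each $z$ is at distance at least $d(x,y)/2$ from $x$ or from $y$. So the upper bound follows from (\ref{eqn_lim}).

Next, we prove a lower bound near the diagonal. The usual Cauchy--Schwarz argument needs symmetry, so we use the resolvent. For $T\in(0,1]$, let
$$g_T(y,x)=\int_0^\infty e^{-s/T}p_s(y,x)\md s.$$
We have $g_T(y,x)\le g_T(x,x)$. For the random walks this follows from the strong Markov property at the hitting time of $x$, and it passes to the limit by dominated convergence, since $\alpha<\gamma$. By (\ref{eqn_lim}), the integral of $g_T(\cdot,x)$ over $B(x,CT^{1/\gamma})$ is at least $T/2$ if $C$ is large. Hence $g_T(x,x)\gtrsim T^{1-\alpha/\gamma}$. By the first bound in (\ref{eqn_lim}), there is a constant $K\ge1$ such that the times $s\notin[T/K,KT]$ contribute at most half of $g_T(x,x)$. So $p_{s_0}(x,x)\gtrsim T^{-\alpha/\gamma}$ for some $s_0\in[T/K,KT]$. By (\ref{eqn_reg}), there is a constant $\veps\in(0,1)$ such that, if $T\le1/(2K)$, then
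$$p_s(y,z)\gtrsim T^{-\alpha/\gamma}\quad\text{for all }s\in[s_0,(1+\veps)s_0],\ y,z\in B(x,\veps T^{1/\gamma}).$$
Given $t\in(0,1]$, take $T=\veps t/(2K)$ and $i=\lfloor t/s_0\rfloor$. Then $1/\veps\le i\le2K^2/\veps$, and $t/i\in[s_0,(1+\veps)s_0]$. The Chapman--Kolmogorov equation with $i$ steps inside $B(x,\veps T^{1/\gamma})$ gives a constant $\veps'>0$ such that
\begin{equation}\label{eqn_NLE}
p_t(x,y)\gtrsim t^{-\alpha/\gamma}\quad\text{whenever }d(x,y)\le\veps't^{1/\gamma},\ t\in(0,1].
\end{equation}

Finally, let $x,y$ be arbitrary. Take the least integer $i\ge1$ with $d(x,y)/i\le\frac{\veps'}3(t/i)^{1/\gamma}$. Then $i\lesssim1+(d(x,y)^\gamma/t)^{1/(\gamma-1)}$. Divide a geodesic from $x$ to $y$ into $i$ equal parts. In the Chapman--Kolmogorov equation with $i$ steps, restrict the integration to the balls of radius $\frac{\veps'}3(t/i)^{1/\gamma}$ around the division points. By (\ref{eqn_NLE}), we get $p_t(x,y)\ge c^it^{-\alpha/\gamma}$. This is the lower bound in (\ref{eqn_HK}).
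\end{proof}

\section{Non-Existence when $\gamma\in(d_w^*,+\infty)$}\label{sec_conv}

In this section, we show that the upper end of the range in Theorem \ref{thm_main} is sharp, and we identify it with $d_w$.

\begin{mythm}\label{thm_converse}
If $M$ carries a $\gamma$-diffusion, then $\gamma\le d_w^*$.
\end{mythm}

\begin{proof}
Let $P_t$ be the semigroup of the diffusion. Given $x\in M$ and $r\le1$, put
$$g=\indi_{B(x,3r/2)},\qquad T=\delta r^\gamma,\qquad u=\frac1T\int_T^{2T}P_sg\,\md s.$$
Then $u$ is continuous. If the constant $\delta$ is small, the upper bound in (\ref{eqn_HK}) gives $u\ge3/4$ on $B(x,r)$ and $u\le1/4$ outside $B(x,2r)$. In $L^2(M;\mu)$, we have $\norm u\le\norm g$ and $\norm{u-P_tu}\le2t\norm g/T$. Since $\mu$ is invariant,
$$\frac12\iint p_t(y,z)(u(y)-u(z))^2\mu(\md y)\mu(\md z)=(u-P_tu,u)\lesssim tr^{\alpha-\gamma}.$$
The lower bound in (\ref{eqn_HK}) with $t=s^\gamma$ gives
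$$\iint_{d(y,z)\le s}(u(y)-u(z))^2\mu(\md y)\mu(\md z)\lesssim s^{\alpha+\gamma}r^{\alpha-\gamma}.$$
Let $\beta<\gamma$. Summing over $s=2^{-i}r$, we see that the pairs with $d(y,z)\le r$ contribute $\lesssim r^{\alpha-\beta}$ to $\Ee_\beta(u)$. The other pairs contribute $\lesssim r^{-\beta}\norm u^2\lesssim r^{\alpha-\beta}$. So the function $\min\{1,(2u-\frac12)_+\}$ verifies $(\mathrm{C}_\beta)$.
\end{proof}

We call $M$ \emph{quasi-self-similar} if there is $K\ge1$ such that every rescaled ball $(B(x,r),d/r)$, $r\le3\diam M$, admits a $K$-bi-Lipschitz embedding into $M$.

\begin{mycor}\label{cor_dw}
Let $M$ be compact, $\alpha$-regular and quasi-self-similar, and let \emph{(AQ)} hold. Assume that $\alpha<2$, or that $\alpha<d_w$. Then $M$ carries a $\gamma$-diffusion for every $\gamma\in(\alpha,d_w)$, and
$$d_w=d_w^*=\sup\{\gamma:M\text{ carries a }\gamma\text{-diffusion}\}.$$
\end{mycor}

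\begin{proof}
Assume that $(\Ee_\beta,\Ff_\beta)$ is regular. Cover $M$ by finitely many balls $B_i$ of radius $1/(4K)$, and take $\psi_i\in\Ff_\beta\cap C(M)$ with $\indi_{B_i}\le\psi_i\le\indi_{2B_i}$. Let $\Psi$ be the embedding of $(B(x,3r),d/r)$, where we enlarge $K$ by a factor 3 beforehand. Let $\psi$ be the maximum of those $\psi_i$ for which $B_i$ meets $\Psi(B(x,r))$. The function $u=\psi\circ\Psi$, extended by zero, satisfies $\indi_{B(x,r)}\le u\le\indi_{B(x,2r)}$. Since $\mu$ is comparable to the Hausdorff measure, a change of variables gives $\Ee_\beta(u)\lesssim r^{\alpha-\beta}(\Ee_\beta(\psi)+1)$. There are only finitely many possible $\psi$, so $(\mathrm{C}_\beta)$ holds. Thus $d_w\le d_w^*$, and in both cases $d_w^*>\alpha$.

Conversely, let $(\mathrm{C}_\beta)$ hold with $\beta>\alpha$. The form $(\Ee_\beta,\Ff_\beta)$ is closed and Markovian. By \cite[Theorem 4.11]{GHL03}, all functions of $\Ff_\beta$ are H\"older continuous. So $\Ff_\beta$ is a subalgebra of $C(M)$ that contains the constants and separates points. By the Stone--Weierstrass theorem, the form is regular. Hence $d_w=d_w^*$, and Theorems \ref{thm_main} and \ref{thm_converse} apply.
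\end{proof}

For example, divide the unit square into $l\times l$ cells, remove one or more rectangles of cells whose closures are disjoint and lie in the open square, and iterate. The resulting carpet is $\alpha$-regular with $\alpha<2$. It is quasi-self-similar, and it satisfies (AQ) with curves running along the boundaries of cells. So Corollary \ref{cor_dw} applies to every such pattern. For the standard carpet, the Brownian motion of \cite{BB92} is a $d_w$-diffusion, and $d_w>2$ (see \cite{Kaj20}). This gives the following result.

\begin{mycor}
Let $\gamma>\log8/\log3$. The Sierpi\'nski carpet with the Euclidean metric and the Hausdorff measure carries a $\gamma$-diffusion if and only if $\gamma\le d_w$. In particular, it carries a diffusion with two-sided Gaussian heat kernel estimates.
\end{mycor}

\begin{myrmk}\label{rmk_sharp}
Let $l$ be odd, and form the carpet $M$ by removing the middle column except for its two end cells. The vertical midline meets $M$ in a Cantor set $Z$ which disconnects $M$. For every $s$, this set is covered by $\lesssim s^{-\eta}$ balls of radius $s$, where $\eta=\log2/\log l$. Run a $\gamma$-diffusion from its invariant distribution. After hitting $B(y,s)$, it spends expected time $\gtrsim s^\gamma$ in $B(y,2s)$, by (\ref{eqn_HK}). So it hits $B(y,s)$ before time 1 with probability $\lesssim s^{\alpha-\gamma}$. Since $p_1>0$, it hits $Z$ before time 1 with positive probability. Hence $\gamma\ge\alpha-\eta$. As $l$ is arbitrary, the lower end $\alpha$ in Theorem \ref{thm_main} cannot be replaced by $\alpha-\veps$ for any fixed $\veps>0$.
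\end{myrmk}

\end{document}
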